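\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Sharp stability for the size and structure of sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $A\subset\Z^d$ be finite, with $A-A$ generating $\Z^d$, and let $V$ be $d!$ times the volume of its convex hull. Granville, Shakan and Walker suggested that the sumset $NA$ attains its eventual size and structure as soon as $N\geqslant V$. We prove this for all but finitely many sets in each dimension. When $|A|$ is at most a small constant multiple of $V$ we obtain the sharp threshold $V-|A|+d+1$. These results follow from a bound on Castelnuovo--Mumford regularity, which establishes the Eisenbud--Goto conjecture for every projective toric variety whose degree is at least $C_d$ times its codimension. We also describe the sets that come close to the extreme.
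\end{abstract}
\maketitle

\section{Introduction}

Throughout, $A\subset\Z^d$ is a finite set for which $A-A$ generates $\Z^d$, and
\[ NA:=\{a_1+\cdots+a_N:\ a_1,\dots,a_N\in A\}. \]
Write $H(A)$ for the convex hull of $A$ and $\ex(H(A))$ for its set of vertices, and put
\[ V:=d!\vol(H(A)),\qquad c:=|A|-d-1. \]
One always has $c<V$. The sets $NA$ eventually settle down in two senses, and we ask how long this can take.

The first sense concerns size. By a theorem of Khovanskii \cite{K92}, there is a polynomial $P_A$ with $|NA|=P_A(N)$ for all large $N$. Let $N_{\Kh}(A)$ be the least positive integer from which this holds.

The second concerns structure. For a vertex $a$, let $\mathcal E(a-A)$ be the set of lattice points lying in the cone generated by $a-A$ but not in the semigroup generated by $a-A$. Granville and Shakan \cite{GS20} proved that
\begin{equation}\label{eq:structure}
NA=(NH(A)\cap\Z^d)\setminus\bigcup_{a\in\ex(H(A))}\big(aN-\mathcal E(a-A)\big)
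\end{equation}
for all large $N$. Let $N_{\Str}(A)$ be the least positive integer from which this holds.

Sharp results are known when $d=1$ (see \cite{GW21,L22}). Curran and Goldmakher \cite{CG21} showed that $N_{\Kh}(A)=V-d-1$ when $|A|=d+2$ and this number is positive, and they bounded both thresholds by $(d+1)V$ when $H(A)$ is a simplex. The first bounds for arbitrary $A$ are due to Granville, Shakan and Walker, who suggested \cite[Section 2]{GSW23} that
\begin{equation}\label{eq:guess}
N_{\Kh}(A)\leqslant V\qquad\text{and}\qquad N_{\Str}(A)\leqslant V.
\end{equation}
Granville, Smith and Walker \cite{GSW25} returned to this question and proved bounds which imply
\[ N_{\Kh}(A)\leqslant |A|^2V-|A|+1,\qquad N_{\Str}(A)\leqslant (d+1)\big(|\ex(H(A))|-d\big)V^2. \]
Our first result gives \eqref{eq:guess} whenever the volume is large.

\begin{Theorem}[Sharp thresholds]\label{thm:sumsets}
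For each $d$ there is an $\eta=\eta(d)>0$ such that, if $V\geqslant1/\eta$, then
\[ N_{\Kh}(A),\ N_{\Str}(A)\leqslant\max\big\{V-|A|+d+1,\ (1-\eta)V\big\}. \]
\end{Theorem}

With respect to a largest simplex with vertices in $A$, every point of $A$ has barycentric coordinates in $[-1,1]$ with denominator at most $V$. So, up to affine equivalence, only finitely many sets in each dimension can violate \eqref{eq:guess}, and for \emph{every} $A$ both thresholds are at most $V-\eta|A|+O_d(1)$.

\begin{Remark}
\emph{The bound is attained in every dimension. For $k\geqslant4$ take
\[ A=\big(\{0,1,k-1,k\}\times\{0\}\big)\cup\big(\{0,1\}\times\{e_1,\dots,e_{d-1}\}\big)\subset\Z\times\Z^{d-1}, \]
so that $V-|A|+d+1=k-2$. At each vertex $a$ the cone on $a-A$ is generated by a lattice basis contained in $a-A$. Hence there are no exceptional points, and $P_A$ is the Ehrhart polynomial of $H(A)$. The point $(k-2,0)$ lies in $(k-3)H(A)$ but not in $(k-3)A$, so both thresholds are at least $k-2$.}
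\end{Remark}

We deduce Theorem \ref{thm:sumsets} from an algebraic statement. Let $S\subset\Z^{d+1}$ be the monoid generated by $A\times\{1\}$, and let $R=\Bbbk[S]$ for a field $\Bbbk$. This is the coordinate ring of a projective toric variety, not necessarily normal, of dimension $d$, degree $V$ and codimension $c$. Let $\reg(A)$ denote the Castelnuovo--Mumford regularity of $R$. The Eisenbud--Goto conjecture \cite{EG84} predicts that $\reg(A)\leqslant V-c$. It fails for general varieties \cite{MP18}, but its toric case, whose relevance to sumsets is pointed out in \cite{GSW25}, is open. Known cases include curves \cite{GLP83}, codimension two \cite{PS98}, smooth simplicial varieties \cite{HH03}, and simplicial varieties of dimension at least three with one singular point \cite{GGG26}. For arbitrary $A$ there is a bound of order $c|A|V$, due to Sturmfels \cite{S97}, and a bound of $V^V(V-1)$, due to Caviglia and Hilmer \cite{CH26}.

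\begin{Theorem}[Regularity]\label{thm:reg}
For each $d$ there is an $\eta=\eta(d)>0$ such that, if $V\geqslant 1/\eta$, then over any field
\[ \reg(A)\leqslant\max\{V-c,\ (1-\eta)V\}. \]
In particular the Eisenbud--Goto bound holds whenever $V\geqslant c/\eta$.
\end{Theorem}

It follows that, with finitely many exceptions in each dimension, the toric ideal of $A$ is generated in degree at most $V$. This is another of the problems discussed in \cite[Section 4]{S97}.

Most of the work goes into an inverse theorem. It says that a nearly extremal set is a small perturbation of one of the $(d+2)$-point sets of Curran and Goldmakher.

\begin{Theorem}[Nearly extremal sets]\label{thm:inverse}
For each $d$ and $\eps>0$ there is an $\eta>0$ with the following property. If $V\geqslant1/\eta$ and $\reg(A)\geqslant(1-\eta)V$, then $A$ contains a set $B$ of $d+2$ points such that $B-B$ generates $\Z^d$,
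\[ \vol(H(B))\geqslant(1-\eps)\vol(H(A)),\qquad\text{and}\qquad A\subset B+\eps\big(H(B)-H(B)\big). \]
\end{Theorem}

Our proofs use compactness and give no value for $\eta$. They leave open \eqref{eq:guess} for sets of small volume, and the Eisenbud--Goto bound when $c>\eta V$.

Several ingredients come from earlier work. The passage from sumsets to graded rings goes back to \cite{K92}, and is developed for regularity in \cite{GGG26} and the papers cited there. Conformal decompositions are used as in \cite[Chapter 4]{S96} and \cite{GSW25}, and the Steinitz lemma as in \cite{EW20}. Proposition \ref{prop:gap} extends the zero-sum pigeonhole argument of \cite{CG21,GSW23} by means of a generic shift, like that of Canny and Emiris \cite{CE00}. Identifying variables in order to lower the degree is a device of Peeva and Sturmfels \cite{PS98}.

Section \ref{sec:inverse} contains the proof of Theorem \ref{thm:inverse}. In Section \ref{sec:exact} we use the structure found there to prove Theorems \ref{thm:reg} and \ref{thm:sumsets}.

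\section{Proof of Theorem \ref{thm:inverse}}\label{sec:inverse}

Here is the plan. If the regularity is close to $V$, then some element of $S$ has its representations in two clusters, far apart from each other. The relation joining the clusters is so long that all other relations among the same points are controlled by a bounded amount of data. In the limit we get a fixed configuration and a linear form with a gap in its values. A sharp bound for such gaps, together with its case of equality, produces $B$.

We begin with the bound for gaps. Elements of a finite set $Y$ are called \emph{letters}, and elements of $\Z_{\geqslant0}^Y$ are called \emph{words}. For $v\in\R^Y$ let $\wt(v)$ be the sum of its entries and write $v=v^+-v^-$ as usual. If $\wt(v)=0$, put $\deg v=\wt(v^+)$. We write $z\sqsubseteq v$ if each $z_y$ lies between $0$ and $v_y$.

A \emph{configuration} is a subgroup $M\subset\Z^Y$ of vectors of weight zero, called \emph{relations}. Put $\Gamma=\Z^Y/M$, which may have torsion. The images of the letters in $\Gamma\otimes\R$ span a polytope $\Pi$, of dimension $e$ say. Normalise measure on $\Pi$ so that an $e$-simplex with vertex set $\sigma\subset Y$ has measure $[\Gamma:\Z\sigma]$, and let $V(M)$ be the measure of $\Pi$. Given a linear form $w$ on $\R^Y$, raise each letter $y$ to height $w(y):=w(e_y)$ and take the convex hull. Let $\ell(p)$ be the length of the vertical chord of this \emph{lifted polytope} above $p\in\Pi$, and set
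\[ W(M,w):=(e+1)\int_\Pi\ell. \]
In this normalisation a pyramid of vertical height $h$ over a lift of $\sigma$ has volume $h[\Gamma:\Z\sigma]$. The number $W(M,w)$ depends only on $w|_M$, and does so continuously and homogeneously.

If $M=\Z\rho$ and $\supp\rho=Y$, then omitting $y$ leaves a simplex of measure $|\rho_y|$, and those with $\rho_y>0$ triangulate $\Pi$. Therefore
\begin{equation}\label{eq:circuit}
V(\Z\rho)=\deg\rho,\qquad W(\Z\rho,w)=|w(\rho)|.
\end{equation}

\begin{Lemma}[Comparing volumes]\label{lem:volumes}
\begin{enumerate}[(i)]
\item We have $W(M,w)\geqslant V(M)\ell(p)$ for all $p\in\Pi$. If equality holds and $\ell(p)>0$, then $\ell(p')<\ell(p)$ for all $p'\neq p$.
\item Restricting to a subset of the letters does not increase $V(M)$ or $W(M,w)$.
\item Let $M$ be obtained from $M'$ by identifying two letters $a,x$ that give distinct points of the polytope of $M'$. Let $\psi(v)$ be the $a$-coordinate of the unique preimage in $M'$ of $v\in M$. Then $V(M')\geqslant V(M)$ and $V(M')\geqslant W(M,\psi)$.
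\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Since $\ell$ is concave, the region under its graph contains the pyramid over $\Pi$ with apex $(p,\ell(p))$. Equality means that the two coincide.

(ii) Delete one letter. If it lies in the span of the others, the polytopes and the indices can only shrink. If not, the old polytopes are pyramids over the new ones, with the same normalised volumes.

(iii) Here $\Gamma=\Gamma'/\Z(a-x)$. Thus $V(M')=(e+1)\int_\Pi\ell'$, where $\ell'$ measures the chords of the polytope of $M'$ in units of $a-x$. Some chord has length at least $1$, so $V(M')\geqslant V(M)$ as in (i). The letters other than $a$ span a copy of the lifted polytope for $\psi$, which gives the second inequality.
\end{proof}

\begin{Proposition}[Extremal gaps]\label{prop:gap}
Let $\mathcal F$ be the set of words in a coset of $M$, and let $*\in Y$. Suppose that $w$ takes the values $\omega$ and $\omega+1$ on $\mathcal F$, and no value between them, and that $W(M,w)\leqslant1$. Then there are $p_0,p_1\in\mathcal F$ with $w(p_i)=\omega+i$ such that $p_1-p_0$ generates the group of relations supported on $\supp(p_1-p_0)\cup\{*\}$.
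\end{Proposition}
\begin{proof}
Choose $p_0,p_1$ with these values of $w$ and with $\deg(p_1-p_0)$ minimal. Put $q=(p_1-p_0)^+$ and $o=(p_1-p_0)^-$, and let $\mathcal G$ be the set of words in $q+M$. No word in $\mathcal G$ has value strictly between $w(o)$ and $w(q)$. By minimality, two words in $\mathcal G$ with values $w(o)$ and $w(q)$ have disjoint supports.

Let $z$ be a vertex of the polytope $(q+\R M)\cap\R^Y_{\geqslant0}$ at which $w$ is least. Its support is linearly independent in $\Gamma\otimes\R$, and $w(z)\leqslant w(q)-1$. For the moment restrict the configuration to $\supp q\cup\supp z$, keeping the same notation. We still have $W(M,w)\leqslant1$.

Triangulate the lower boundary of the lifted polytope. For each maximal simplex $\sigma$ let $w_\sigma$ be the linear form on $\Gamma\otimes\R$ that agrees with $w$ on $\sigma$. Then $w_\sigma(y)\leqslant w(y)$ for every letter $y$, and $\phi:=\max_\sigma w_\sigma$ is subadditive and equals $w_\sigma$ on the cone over $\sigma$. Choose $\theta\in\Gamma\otimes\R$ so that no point of $\theta+\Gamma$ lies in a proper subspace spanned by letters. Call $\gamma\in\Gamma$ a \emph{state of type $\sigma$} if $\theta+\gamma\in\sum_{y\in\sigma}(0,1)y$. There are $[\Gamma:\Z\sigma]$ states of type $\sigma$, and so $V(M)$ in all.

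Form a matrix with a row for each state and a column for each letter $x$ of $q$, counted with multiplicity, whose entries are $w(x)-w_\sigma(x)\geqslant0$. Each row sum is
\[ w(q)-w_\sigma(z)\geqslant w(q)-w(z)\geqslant1. \]
Each column sum is the total volume of the pyramids joining the lift of $x$ to the lower simplices, so is at most $W(M,w)\leqslant1$. By Hall's theorem we may assign distinct columns to the states so that all the selected entries are positive.

Suppose that $x$ is assigned to a state $\gamma$ of type $\sigma$. Taking integer parts in the cone containing $\theta+\gamma+x$, we get $\gamma+x=\gamma'+o_\gamma$ in $\Gamma$, where $\gamma'$ is a state of some type $\sigma'$ and $o_\gamma$ is a word on $\sigma'$. For small $\eps>0$,
\begin{align*}
\phi(\theta+\gamma')+w(o_\gamma)=\phi(\theta+\gamma+x)&\leqslant\phi(\theta+\gamma+\eps x)+(1-\eps)w(x)\\
&=\phi(\theta+\gamma)+\eps w_\sigma(x)+(1-\eps)w(x)<\phi(\theta+\gamma)+w(x).
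\end{align*}
The map $\gamma\mapsto\gamma'$ has a cycle. Summing around it gives words $q_1\leqslant q$ and $o_1$ with $q_1-o_1\in M$ and $\wt(q_1)\leqslant V(M)$. If $p$ is their common barycentre, then
\begin{equation}\label{eq:cycle}
0<w(q_1)-w(o_1)\leqslant\wt(q_1)\ell(p)\leqslant V(M)\ell(p)\leqslant W(M,w)\leqslant1.
\end{equation}
As $q-q_1+o_1\in\mathcal G$, all the weak inequalities are equalities, and this word has support disjoint from that of $q$. Hence $q_1=q$ and $\supp o_1\subset\supp z$.

Now return to the full configuration and repeat the argument with $-w$ and $o_1$ in place of $w$ and $q$. We obtain $q_2\in\mathcal G$ with $w(q_2)=w(q)$ and with linearly independent support. Moreover, equality holds in \eqref{eq:cycle} for a configuration containing $Z:=\supp q_2\cup\supp o_1$. There $\ell(p)=1/\wt(q)$, and $p$ is the only maximum of $\ell$.

Put $\rho=q_2-o_1$. Suppose that some real relation on $Z$ is not a multiple of $\rho$. Subtracting a multiple of $\rho$ and changing sign if necessary, we may write it as $v'-v''$, where $v'$ and $v''$ have weight zero, are supported on $\supp q_2$ and $\supp o_1$, and satisfy $w(v')\geqslant w(v'')$. For small $\eps>0$ the vectors $q_2+\eps v'$ and $o_1+\eps v''$ have a common barycentre $p'$ with $\ell(p')\geqslant\ell(p)$, and $p'\neq p$ by linear independence. This is impossible. Replace $p_0,p_1$ by $p_0-o+o_1$ and $p_1-q+q_2$. If $\rho/k\in M$ with $k\geqslant2$, then $p_0+\rho/k$ is a word of value $\omega+1/k$. So $\rho$ generates the relations on $Z$.

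We are done unless $*$ lies outside $Z$ but in its span. In that case $W=1$ for $Z$, by \eqref{eq:circuit}, while $W\leqslant1$ for $Z\cup\{*\}$. So $*$ lies in the group generated by $Z$, and its lift lies in the lifted simplex on $Z$, with barycentric coordinates $\alpha$ say. There is therefore a relation $v=e_*-\alpha+t\rho$ with $0\leqslant t<1$, and $w(v)=t$. If $t>0$, then $p_0+t\rho$ is positive on $Z$, so all entries of $p_0+v$ exceed $-1$, and $p_0+v$ is a word of forbidden value. Thus $t=0$, and $\alpha=e_y$ for some $y\in Z$. Replacing $y$ by $*$ in $p_0$ and $p_1$ finishes the proof.
\end{proof}

\emph{From here until the proof of Theorem \ref{thm:reg} is complete, we fix $d$ and a sequence of sets $A$ (and fields) for which}
\begin{equation}\label{eq:sequence}
V\to\infty,\qquad N:=\reg(A)\geqslant(1-o(1))V.
\end{equation}
All objects are sequences, with the index suppressed. Limits are taken along a fixed non-principal ultrafilter, and assertions are made for a set of indices in that ultrafilter. Thus a bounded integer is constant, and two letters are either equal or distinct. Implied constants may depend on the sequences involved but not on the index, and $X\gg Y$ means that $X\geqslant\eps Y$ for some constant $\eps>0$.

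Identify $A$ with $A\times\{1\}$, and write $\wt(\beta)$ for the last coordinate of $\beta\in\Z^{d+1}$. The \emph{sum} of $z\in\R^A$ is $Az=\sum z_aa$, and a relation is an integer vector with sum zero. In $\R^A$, the symbol $O(1)$ denotes a vector with boundedly many non-zero entries, all bounded. In $\R^{d+1}$ it refers to the norm whose unit ball is the convex hull of $A\cup(-A)$. Using coordinates with respect to a largest simplex in $A$, we see that this simplex has volume $\gg V$, and that
\begin{equation}\label{eq:ball}
\text{a ball of bounded radius contains $O(V)$ points of $\Z^{d+1}$.}
\end{equation}

For $F\subset A$ let $a_F$ be the sum of the elements of $F$. For $E\subset A$ define the simplicial complex
\[ \Delta(E,\beta):=\{F\subset E:\ \beta-a_F\in S\}. \]
The group $H_j(E,\beta):=\widetilde H_{j-1}(\Delta(E,\beta);\Bbbk)$ is the degree $\beta$ part of the $j$th Koszul homology of $R$ with respect to the variables in $E$; for $E=A$ it gives the Betti numbers of $R$ \cite[Theorem 9.2]{MS05}. Call $(E,\beta)$ \emph{critical} if $H_j(E,\beta)\neq0$ for $j=\wt(\beta)-N$.

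\begin{Lemma}[Critical pairs]\label{lem:critical}
If $(E',\beta')$ is critical and $E\subset E'$, then $(E,\beta'-a_T)$ is critical for some $T\subset E'\setminus E$. There is a $b\in\Z^{d+1}$ of weight $N+O(1)$ such that every $E$ of bounded size belongs to a critical pair $(E,\beta)$ with $\beta=b+O(1)$.
\end{Lemma}
\begin{proof}
The first claim follows from the exact sequences
\[ H_j(E,\beta)\to H_j(E\cup\{y\},\beta)\to H_{j-1}(E,\beta-y). \]
For the second, the local cohomology $H^i_{\mathfrak m}(R)$ is non-zero in degree $N-i$ for some $i\leqslant d+1$ \cite[Chapter 4]{E05}. By local duality, the minimal free resolution of $R$ has a generator of degree at least, and hence exactly, $N+j$ in position $j=|A|-i$. Write its multidegree as $b+a_A$. Then $(A,b+a_A)$ is critical and $\wt(b)=N-i$. The first claim gives a critical pair $(E,b+a_G)$ with $G\subset A$. Since $H_j(E,\cdot)=0$ for $j>|E|$, we have $|G|\leqslant|E|+d+1$.
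\end{proof}

If $z\in\R^A_{\geqslant0}$ has support of bounded size and $Az=b+O(1)$, its \emph{profile} is $\bar z:=\lim z/N$. This is a finitely supported probability vector on the set of letters. The profiles form a convex set $K$, which is non-empty by Carath\'eodory's theorem. A letter $a$ is \emph{active} if $\mu_a>0$ for some $\mu\in K$. A word $m$ \emph{avoids} $a$ if $Am=b+O(1)$ and $Am-a\notin S$. Taking $E=\{a\}$ in Lemma \ref{lem:critical} shows that every letter is avoided by some word.

\begin{Lemma}[Bounded support]\label{lem:support}
If $m$ avoids an active letter $a$, then $|\supp m|=O(1)$, uniformly over all words with the same sum.
\end{Lemma}
\begin{proof}
Take $z$ as above with $z_a\gg N$, and put $n=\wt(m)$. By the Steinitz lemma \cite{GS80}, vectors of norm at most $1$ in $\R^{d+1}$ with sum zero can be ordered so that all partial sums have norm at most $d+1$. So we may order the letters of $m$ in such a way that the word $q_t$ formed by the first $t$ of them has $Aq_t=(t/n)b+O(1)$. Reversing the order if necessary, the set $X$ of letters occurring after position $n/2$ has at least $|\supp m|/2$ elements.

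Choose a constant integer $C$ with $Cz_a\geqslant n$. For $y\in X$ and multiples $t\leqslant n/2$ of $C$, the lattice points $Aq_t+y-A\lfloor tz/n\rfloor$ have bounded norm. They are distinct. Indeed, if $(t,y)$ and $(t',y')$ gave the same point with $t<t'$, then the subword $q_{t'}-q_t+e_{y'}$ of $m$ would have the same sum as $e_y+\lfloor t'z/n\rfloor-\lfloor tz/n\rfloor$, which contains $a$. By \eqref{eq:ball}, $|X|N=O(V)$.
\end{proof}

Let $\mathcal S$ be the real span of the relations that are $O(1)$, regarded as finitely supported functions on the set of letters.

\begin{Lemma}[Moving by bounded relations]\label{lem:move}
Let $m$ be a word of bounded support with $Am=b+O(1)$. If $\mu\in K$ and $\mu-\bar m\in\mathcal S$, then some word of bounded support has sum $Am$ and profile $(\bar m+\mu)/2$.
\end{Lemma}
\begin{proof}
As $\mathcal S$ is a rational space, $(\mu-\bar m)/2=\sum\lambda_is_i$ for bounded relations $s_i$ supported on $\supp\bar m\cup\supp\mu$. Take $m+\sum\lfloor\lambda_iN\rfloor s_i$.
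\end{proof}

\begin{Lemma}[Only one long direction]\label{lem:direction}
The set $K-K$ spans a space of dimension exactly one modulo $\mathcal S$.
\end{Lemma}
\begin{proof}
Take $\mu=\bar z\in K$, a letter $a$ with $\mu_a>0$, and a word $m$ avoiding $a$. By Lemma \ref{lem:move}, $\mu-\bar m\notin\mathcal S$. Suppose that $\mu-\bar m$ and $\mu'-\bar m$ are independent modulo $\mathcal S$, where $\mu'=\bar z'\in K$. Let $C$ be a large constant integer. For multiples $s,t\in[0,N/2]$ of $C$ put
\[ z(s,t):=m+\frac sN(z-m)+\frac tN(z'-m)\geqslant0. \]
By \eqref{eq:ball}, $A\lfloor z(s,t)\rfloor$ takes $O(N)$ values, so it is constant on a set of $\gg N/C^2$ pairs. Two such pairs give a relation $v=\lfloor z(s',t')\rfloor-\lfloor z(s,t)\rfloor$.

If $s'>s$ and $t'\geqslant t$, then each entry of $m+v$ differs by less than $1$ from that of $z(s'-s,t'-t)$. So $m+v$ is a word, and it contains $a$ once $Cz_a\geqslant N$. This is impossible. Hence the pairs can be listed with $s$ non-decreasing and $t$ decreasing, and two consecutive ones differ by some $(s_0,t_0)$ with $C\leqslant|s_0|+|t_0|=O(C^2)$. The corresponding $v$ is a bounded relation, and its entries differ by at most $1$ from those of $s_0(\mu-\bar m)+t_0(\mu'-\bar m)$. All these vectors are supported on one finite set, independent of $C$. For large $C$ this contradicts independence modulo $\mathcal S$.
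\end{proof}

\begin{Lemma}[Two clusters]\label{lem:clusters}
There are disjoint non-empty finite sets of letters $I,J$ with the following property. Let $(I\cup J,\beta)$ be critical, with $\beta=b+O(1)$. Then every word of bounded support with sum $\beta$ has its profile supported in $I$ or in $J$, and each of $I$ and $J$ is the support of such a profile.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:direction} there is a non-constant affine function $\xi$ on $K$ such that $\xi(\mu)=\xi(\mu')$ exactly when $\mu-\mu'\in\mathcal S$. Let $m$ avoid an active letter $a$. By Lemma \ref{lem:move}, the $a$-coordinate vanishes on the level set of $\xi$ through $\bar m$. This level must be the minimum or the maximum of $\xi$, since otherwise we could join a point with $\mu_a>0$ to a point on the other side of the level set. A word avoiding a letter of $\supp\bar m$ must then lie at the opposite extreme. So both extremes are attained, on sets $K^-$ and $K^+$ say.

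Let $I$ and $J$ be the unions of the supports of the points of $K^-$ and of $K^+$. Every active letter vanishes on $K^-$ or on $K^+$, so $I\cap J=\emptyset$. A word avoiding a letter of $J$ has profile in $K^-$. By Lemma \ref{lem:move} it can be changed, keeping its sum, so that its profile is positive on any given finite subset of $I$. Thus $I$ is finite by Lemma \ref{lem:support}, and likewise $J$.

The complex $\Delta(I\cup J,\beta)$ has non-zero homology, so is not a cone. Hence for $a\in J$ there is an $F\subset I\cup J$ with $\beta-a_F\in S$ and $\beta-a_F-a\notin S$. The previous paragraph now gives a word with sum $\beta$ whose profile has support $I$, and similarly for $J$. Finally, suppose that a word with sum $\beta$ has a profile outside $K^-\cup K^+$. Its level set contains a point that is positive on all of $I\cup J$. Lemma \ref{lem:move} then shows that $\Delta(I\cup J,\beta)$ is a full simplex, which is a contradiction.
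\end{proof}

We choose $\beta$ with a little care, for use in Section \ref{sec:exact}. Let $E_1$ be the set of letters $y$ such that all $d$-simplices with vertices in $A\setminus\{y\}$ have volume $o(V)$. These letters are vertices of a largest simplex, so $|E_1|\leqslant d+1$. By Lemma \ref{lem:critical} we may fix critical pairs
\begin{equation}\label{eq:beta}
(I\cup J\cup E_1,\beta^*)\quad\text{and}\quad(I\cup J,\beta),\qquad \beta^*=b+O(1),\quad\beta=\beta^*-a_T,\quad T\subset E_1.
\end{equation}
Take two words with sum $\beta$ whose profiles are supported in $I$ and in $J$, and let $A_0$ be the union of their supports. Among all such pairs of words on $A_0$, \emph{fix} a pair $m,m'$ for which $u:=m'-m$ has least degree. (At each index the two kinds of word are distinguished by whether more than half of their letters lie in $I$.) Then $\deg u\sim N$.

Let $L$ be the lattice of relations on $A_0$. If $v\in L$ and $v\sqsubseteq u$, then $m+v$ is a word of one of the two kinds, so $v\in\{0,u\}$ by minimality. Consequently
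\begin{equation}\label{eq:primitive}
v\in L,\quad z\sqsubseteq u,\quad\|v-z\|_\infty<1\quad\Longrightarrow\quad v\in\{0,u\}.
\end{equation}

\begin{Lemma}[A bounded basis]\label{lem:basis}
The lattice $L$ has a basis consisting of $u$ and vectors of the form $tu+O(1)$ with $0\leqslant t<1$.
\end{Lemma}
\begin{proof}
The non-zero maximal minors of a basis of $L$ are, up to sign, the indices $[\Z A_0:\Z\sigma]$ for bases $\sigma\subset A_0$. These are at most $V$, so $L$ has covolume $O(V)$. The vector $u$ is primitive, and the orthogonal projection of $L$ along $u$ has covolume $O(V/N)=O(1)$. By \eqref{eq:primitive} its non-zero vectors have length at least $1$. By Minkowski's second theorem it has a bounded basis, which we lift.
\end{proof}

Let $\Lambda$ be the group of elements of $L$ having constant coordinates in this basis. Each $v\in\Lambda$ is $tu+O(1)$ with $t$ bounded, and $\tau(v):=\lim t$ defines a homomorphism $\Lambda\to\R$. Call a letter $y$ \emph{heavy} if $|u_y|\to\infty$, and \emph{light} otherwise. For light $y$, the map $v\mapsto v_y$ is a constant integer form in the coordinates. For heavy $y$ and $v\in\Lambda$ we have $v_y=(\tau(v)+o(1))u_y$. Therefore Lemma \ref{lem:clusters} implies that
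\begin{equation}\label{eq:blocked}
\text{if $v\in\Lambda$ and $0<\tau(v)<1$, then $m+v$ is negative at some light letter.}
\end{equation}
Let $\Lambda_1\subset\Lambda$ consist of the elements vanishing at all light letters, let $\Lambda_0=\Lambda_1\cap\ker\tau$, and let $\mathcal T\subset\R^{A_0}$ be the span of $\Lambda_0$. The lattice $L\cap\mathcal T$ has a basis of vectors of the form $o(1)u+O(1)$. Taking their exterior product shows that its covolume is $o(N)$.

\begin{Lemma}[Decomposing modulo $\mathcal T$]\label{lem:decompose}
Let $v\in\Lambda$ with $\tau(v)>0$. There are boundedly many real vectors $r_i\in v+\mathcal T$ and numbers $\lambda_i>0$ such that $\lambda_ir_i\sqsubseteq v$,
\[ \sum\lambda_i=1+o(1),\qquad\sum\lambda_i\deg r_i=(\tau(v)+o(1))N, \]
and no non-zero element of $\mathcal T$ is supported on $\supp r_i$.
\end{Lemma}
\begin{proof}
First suppose that $s\in\mathcal T$ and $s\sqsubseteq u$. The points of $\mathcal T$ at $\ell^\infty$-distance less than $1$ from the segment $[-s,s]$ form a symmetric convex body of volume $\gg\deg s$. It contains no non-zero point of $L$, by \eqref{eq:primitive} and because $u\notin\mathcal T$. Minkowski's theorem gives $\deg s=o(N)$. The same follows for $s\in\mathcal T$ with $s\sqsubseteq v$, as then $s/(2\tau(v))\sqsubseteq u$.

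Write $v=\sum z_i$, where the $z_i\sqsubseteq v$ are at most $|A_0|$ vectors of minimal support in the space $\R v\oplus\mathcal T$ (see \cite[Chapter 4]{S96}). Say $z_i\in\lambda_iv+\mathcal T$, so that $\sum\lambda_i=1$. If $\lambda_i\leqslant0$, the first paragraph applies to $s=(z_i+|\lambda_i|v)/(1+|\lambda_i|)$, and shows that $\lambda_i=o(1)$ and $\deg z_i=o(N)$. Discard these terms, and put $r_i=z_i/\lambda_i$ for the others.
\end{proof}

We can now bring in Proposition \ref{prop:gap}.

\begin{Lemma}[The limiting configuration]\label{lem:limit}
There are $\rho,v_0\in\Lambda$ with $\tau(\rho)\geqslant1$ and $\tau(v_0)=0$ such that
\begin{enumerate}[(i)]
\item $m+v_0$ and $m+v_0+\rho$ are non-negative at all light letters;
\item if $v\in L$ vanishes at every light letter at which $\rho$ vanishes, then $v\in\Z\rho+\mathcal T$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{eq:blocked}, $\tau(\Lambda_1)$ does not meet $(0,1)$. If $\Lambda_1\neq\Lambda_0$, take $v_0=0$ and let $\rho\in\Lambda_1$ give the positive generator of $\tau(\Lambda_1)$.

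So assume that $\Lambda_1=\Lambda_0$. Then $\mathcal T$ is the space of all real relations on the heavy letters. Identify all heavy letters to a single letter $*$, and let $M$ be the image of $L$. This is a fixed configuration, isomorphic to $\Lambda/\Lambda_0$, on which $\tau$ is defined. We claim that $W(M,\tau)\leqslant1$.

Lemma \ref{lem:decompose} gives $u^*\in u+\mathcal T$, with $\deg u^*\geqslant(1-o(1))N$, whose heavy letters are linearly independent. Extend them to a maximal independent set $X$ of heavy letters, and delete the other heavy letters from $A_0$. For a real relation $v$ on $A_0$, let $\pi(v)$ be the unique element of $v+\mathcal T$ vanishing at the deleted letters. Thus $\pi(u)=u^*$. If $v=O(1)$ then $\pi(v)=o(N)$, by Cramer's rule and the bound for the covolume of $L\cap\mathcal T$. Let $X^+=\{y\in X:u^*_y>0\}$ and $\psi(v)=\sum_{y\in X^+}\pi(v)_y$. Then $\psi$ is a linear form on $M$, and
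\[ \psi(u)=\deg u^*+O(1),\qquad\psi(v)/\psi(u)\to\tau(v)\quad\text{for }v\in\Lambda. \]
Identify the letters of $X^+$ with one another, then those of $X\setminus X^+$, and finally the two resulting letters. This produces a subgroup $M^*$ of finite index in $M$. By Lemma \ref{lem:volumes},
\[ V\geqslant W(M^*,\psi)=[M:M^*]\,W(M,\psi)\geqslant(W(M,\tau)-o(1))\psi(u), \]
and the claim follows from \eqref{eq:sequence}.

Let $[u]$ be the image of $u$ in $M$. The words $[u]^-$ and $[u]^+$ have values differing by $1$ under any linear extension of $\tau$. As $m\geqslant u^-$, \eqref{eq:blocked} shows that no word in their coset has an intermediate value. Apply Proposition \ref{prop:gap}, and lift $p_0-[u]^-$ and $p_1-p_0$ to $v_0$ and $\rho$.
\end{proof}

\begin{Lemma}[A long circuit]\label{lem:circuit}
There is a relation $r$ which generates all relations on its support and has degree $D\sim V\sim N$. With $\hat m:=m+v_0$, it has the following properties.
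\begin{enumerate}[(i)]
\item If $r_y\to-\infty$ then $m_y\geqslant|u_y|\gg|r_y|$. If $r_y\to+\infty$ then $m'_y\geqslant u_y\gg r_y$.
\item Both $\hat m$ and $\hat m+r$ are non-negative at all light letters.
\item If a relation $v$ on $A$ is $\theta r+O(1)$ with $0<\lim\theta<1$, then $\hat m+v$ is negative at some light letter.
\item If $0<t=o(1)$ and $v$ is a relation of bounded support with $v\geqslant-O(t)m$, then there is no $j$ with $r_j\gg D$ and $v_j\gg tD$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Apply Lemma \ref{lem:decompose} to $\rho$. By Lemma \ref{lem:limit}(ii), a relation on $\supp r_i$ lies in $\Z r_i+\mathcal T$, and hence in $\Z r_i$. So these relations are generated by $k_ir_i$ for a positive integer $k_i$, and $k_i\deg r_i\leqslant V$ by \eqref{eq:circuit} and Lemma \ref{lem:volumes}. Therefore
\[ (\tau(\rho)+o(1))N=\sum\lambda_i\deg r_i\leqslant(1+o(1))V. \]
This forces $\tau(\rho)=1$ and $N\sim V$. For the largest $\lambda_i$ it also forces $\deg r_i\sim V$, and so $k_i=1$. Let $r$ be this $r_i$. Since $\lambda_i\gg1$, $\lambda_ir\sqsubseteq\rho$, and $r$ agrees with $\rho$ at the light letters, (i) and (ii) hold.

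For (iii), round the coordinates of $\theta(\rho-r)\in\mathcal T$ in a basis of $\Lambda_0$ to get a relation $s\in\mathcal T$. At each heavy letter $y$ we have $(\hat m+v+s)_y=m_y+(\theta+o(1))u_y>0$. If (iii) failed, $\hat m+v+s$ would be a word contradicting Lemma \ref{lem:clusters}.

For (iv), note that $j\in J$ by (i). For a small constant $\eps>0$ the word $m+\lfloor\eps/t\rfloor v$ is at least $m/2$. Its profile would meet both $I$ and $J$.
\end{proof}

These properties remain true if we exchange $m$ with $m'$ and replace $(r,\hat m)$ by $(-r,\hat m+r)$. We refer to this as \emph{symmetry}.

Extend $\supp r$ to a set $B\subset A$ of $d+2$ letters spanning $\R^{d+1}$. By \eqref{eq:circuit}, $d!\vol(H(B))=[\Z^{d+1}:\Z B]\,D$. As $D\sim V$, the index is $1$. So $\Z^{d+1}=\Z^B/\Z r$, and $H(B)$ has normalised volume $D$. Let $i^*$ and $j^*$ be letters at which $r$ is least and greatest. Then $-r_{i^*}\gg D$ and $r_{j^*}\gg D$.

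\begin{Lemma}[Almost convex coordinates]\label{lem:coordinates}
Each $a\in A$ is the sum of a vector $\alpha\in\R^B$ with all entries at least $-o(1)$.
\end{Lemma}
\begin{proof}
Start from any $\alpha\in\R^B$ with sum $a$. A simplex joining $a$ to a facet of $H(B)$ from the outside has normalised volume at most $V-D=o(D)$. If $r_l=0$, applying this to the facet opposite $l$ gives $D\alpha_l\geqslant-o(D)$. For $r_l\neq0$ put $\chi_l=\alpha_l/|r_l|$. When $r_i<0<r_j$, the set $B\setminus\{i,j\}$ spans a facet, and the signed volume of its join with $a$ is $|r_i|r_j(\chi_i+\chi_j)$. This number therefore lies between $-o(D)$ and $V$. We claim that
\[ \chi_i+\chi_j\geqslant-\eps/|r_i|-\eps/r_j\qquad\text{for some }\eps=o(1). \]
This is immediate if $r_j\gg D$. Otherwise write $\chi_i+\chi_j=(\chi_i+\chi_{j^*})+(\chi_{i^*}+\chi_j)-(\chi_{i^*}+\chi_{j^*})$, and note that the last bracket is $O(1/D)=o(1/r_j)$. Now replace $\alpha$ by $\alpha+tr$, where $t=\min_{r_i<0}(\chi_i+\eps/|r_i|)$.
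\end{proof}

\begin{Lemma}[Layers]\label{lem:layers}
Each $a\in A$ is the sum of a vector $\tilde a\in\Z^B$ of the form
\[ \tilde a=e_l+\delta_a,\qquad\delta_a=t_ar+o(1),\qquad|t_a|\leqslant\tfrac12,\qquad t_ar_l=o(1), \]
for some $l=l(a)\in B$. The error terms are uniform in $a$.
\end{Lemma}
\begin{proof}
For $a\in B$ take $l=a$ and $t_a=0$. For the rest it suffices to treat an arbitrary sequence of letters $a\notin B$, since we may choose the worst letter at each index. Take $\alpha$ from Lemma \ref{lem:coordinates}, and choose $|t|\leqslant\frac12$ so that $\tilde a=\alpha+tr$ is integral. As $\wt(\alpha)=1$, we need an $l$ with $\alpha_l\to1$ and $tr_l\to0$. Suppose there is none.

\textbf{Case I: $t\not\to0$.} Take $\theta\in(0,1)$ with $\theta\equiv-t\pmod1$, and let $v=e_a-\alpha+\theta r$. At a light letter $l\in B$, Lemma \ref{lem:circuit}(ii) gives
\[ (\hat m+v)_l\geqslant\min(\theta,1-\theta)|r_l|-\alpha_l>-1, \]
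because $\alpha_l\leqslant1+o(1)$, and $\lim\alpha_l<1$ if $r_l=0$. This contradicts Lemma \ref{lem:circuit}(iii).

\textbf{Case II: $t\to0$.} By symmetry assume that $t\leqslant0$, and let $v=e_a-\tilde a$. If $\tilde a_l\geqslant1$ then $tr_l\geqslant1-\alpha_l$, so our supposition gives $tr_l\gg1$. Hence $r_l\to-\infty$ and $\tilde a_l=O(|t|m_l)$. There is at least one such $l$, so $t<0$ and $v\geqslant-O(|t|)m$. As $a\notin B$, some $\tilde a_j\leqslant-1$, and then $|t|r_j\geqslant1-o(1)$. If $|t|D$ is bounded, then $r_j\gg D$ and $v_j\gg|t|D$. If not, then $v_{j^*}\gg|t|D$. Either conclusion contradicts Lemma \ref{lem:circuit}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
If the theorem failed for some $d$ and $\eps$, there would be a sequence of counterexamples satisfying \eqref{eq:sequence}. The set $B$ constructed above generates the lattice and has normalised volume $D\sim V$. By Lemma \ref{lem:layers}, $a-l(a)$ is the sum of the vector $\delta_a-t_ar$, which has weight zero and entries $o(1)$. So it lies in $o(1)(H(B)-H(B))$, a contradiction.
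\end{proof}

\section{Proof of Theorems \ref{thm:sumsets} and \ref{thm:reg}}\label{sec:exact}

We keep the sequence \eqref{eq:sequence} and the notation of the last section, and aim to show that $N\leqslant V-c$ exactly. We shall pass to another critical pair whose complex is a union of two simplices. It yields a relation of degree $N+1$, which we compare with $r$.

The \emph{layer} of $l\in B$ is the set of $a\in A$ with $l(a)=l$. Call it \emph{narrow} if $t_a=o(1)$ throughout the layer, and \emph{wide} otherwise. Let $E_2$ be the set of $l\in B$ whose layer is just $\{l\}$. If $|r_l|\gg D$ then $l\in E_2$, since $t_ar_l=o(1)$ forces $\delta_a=0$. In particular $i^*,j^*\in E_2$.

\begin{Lemma}[Removing wide layers]\label{lem:narrow}
There is a critical pair $(E_2,\beta')$ such that $\beta'-\beta$ is a signed sum of boundedly many letters from narrow layers. No word with sum $\beta$ or $\beta'$ contains a letter from a wide layer.
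\end{Lemma}
\begin{proof}
If the layer of $l$ is wide, then $r_l=0$. The $l$-coordinate is then a well-defined form on $\Z^B/\Z r$, equal to $1$ on this layer and $0$ on all other letters. Suppose that it is positive at $\beta$. Then $\hat m_a\geqslant1$ for some $a$ in the layer. As the layer is wide and $t_l=0$, it contains an $a'$ with $t_a-t_{a'}\not\to0\pmod1$. For a suitable integer $n$, the relation
\[ e_{a'}-e_a+(\delta_a-\delta_{a'}+nr)=e_{a'}-e_a+\theta r+o(1) \]
has $0<\lim\theta<1$, and contradicts Lemma \ref{lem:circuit}(ii) and (iii). So words with sum $\beta$ use only narrow layers. By Lemma \ref{lem:clusters}, the letters of $I\cup J$ lie in narrow layers.

The simplex $B\setminus\{j^*\}$ has volume $\gg V$, so it contains $E_1$. Its volume is unchanged if a letter $l$ with $r_l=0$ is replaced by another letter of its layer. Hence the letters of $E_1$ also lie in narrow layers.

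In view of \eqref{eq:beta} and Lemma \ref{lem:critical}, it remains to show that $E_2\subset I\cup J\cup E_1$. Let $l\in E_2$. If $|r_l|\gg D$, then $l\in I\cup J$ by Lemma \ref{lem:circuit}(i). Suppose that $r_l=o(D)$. Any $d+1$ letters other than $l$ are the sums of bounded vectors $\alpha^{(0)},\dots,\alpha^{(d)}\in\R^B$ whose $l$-coordinates are $o(1)$. Their simplex has normalised volume $|\det(r,\alpha^{(0)},\dots,\alpha^{(d)})|=o(D)$. So $l\in E_1$.
\end{proof}

In each narrow layer let $f_l$ and $g_l$ be the letters with least and greatest $t_a$. For a wide layer put $f_l=g_l=l$.

\begin{Lemma}[Two extreme words]\label{lem:extreme}
There are $h^0,h^1\in\Z^B_{\geqslant0}$, both of weight $N+1$, such that
\begin{equation}\label{eq:extreme}
\sum_{l\in B}\big(h^1_l\tilde g_l-h^0_l\tilde f_l\big)=r.
\end{equation}
Moreover $h^1_{j^*}\gg D$, and $\min(h_l^0,h^1_l)=0$ whenever $f_l=g_l$.
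\end{Lemma}
\begin{proof}
Apart from the letters of $B$, only letters from narrow layers occur in this proof. For $v\in\Z^B$ write $v\approx tr$ if $v_j=tr_j+o(1+|tr_j|)$ for all $j$. Each $v_j$ is then either $0$ or $(1+o(1))tr_j$.

Define $\Phi\colon\Z^B\to\Z^B$ by $\Phi e_l=\tilde f_l$. The vector $\delta_{f_l}$ is supported on letters $j$ with $|r_j|>|r_l|$, so $\Phi$ is unitriangular. If $z_j=O(|tr_j|)$ for all $j$, then the $j$th entry of $(\Phi-1)z$ is $O(\sum_l|tr_l||t_{f_l}r_j|)=o(|tr_j|)$. Hence $v\approx tr$ implies $\Phi^{-1}v\approx tr$. In particular $\Phi^{-1}r\approx r$, and for $a$ in the layer of $l$,
\[ \Phi^{-1}\tilde a=e_l+\delta'_a,\qquad\delta'_a\approx t_a'r,\qquad0\leqslant t'_a:=t_a-t_{f_l}=o(1). \]
For a word $z$, define its \emph{lift} $\tilde z=\sum z_a\tilde a$, and let $h_l(z)$ be the number of its letters in the layer of $l$. Then $\Phi^{-1}\tilde z=h(z)+\sum z_a\delta'_a$, and so
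\begin{equation}\label{eq:dominate}
(\Phi^{-1}\tilde z)_l\geqslant h_l(z)\qquad\text{unless }r_l\to-\infty.
\end{equation}

We claim that $m_at'_a=o(1)$ for each $a$. If not, the relation $v=e_{f_l}-e_a+\delta_a-\delta_{f_l}$ satisfies $v\geqslant-O(t'_a)m$, by Lemma \ref{lem:circuit}(i). The non-zero vector $\delta_a-\delta_{f_l}=t'_ar+o(1)$ has a positive entry, so $v_{j^*}\sim t'_ar_{j^*}$. This contradicts Lemma \ref{lem:circuit}(iv). It follows that
\begin{equation}\label{eq:lift}
(\Phi^{-1}\tilde m)_{j^*}=o(D),\qquad(\Phi^{-1}\tilde m)_i\gg|r_i|\quad\text{whenever }r_i\to-\infty.
\end{equation}

Next, $\tilde m'=\tilde m+nr$ for an integer $n$, and \eqref{eq:dominate} and \eqref{eq:lift} at $j^*$ give $n\geqslant1$. Suppose that $n\geqslant2$. Put $z=m+\theta u$ with $\theta=\lfloor n/2\rfloor/n$, so that $\sum z_a\tilde a$ is integral. Writing $\{\cdot\}$ for the fractional part,
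\[ z+\sum_{a\notin B}\{z_a\}(\tilde a-e_a) \]
is an integer vector with sum $\beta$. It is non-negative: if $\tilde a_j<0$, then $|r_j|\to\infty$ and $\tilde a_j=o(|r_j|)$, whereas $z_j\geqslant|u_j|/3\gg|r_j|$. Its profile is that of $z$, contrary to Lemma \ref{lem:clusters}. So $\tilde m'=\tilde m+r$.

By Lemma \ref{lem:narrow}, adding boundedly many vectors $\pm\tilde a$ to $\tilde m$ gives a vector $\gamma\in\Z^B$ with sum $\beta'$. Put $h^0=\Phi^{-1}\gamma$. The estimates \eqref{eq:lift} also hold for $h^0$. Every word with sum $\beta'$ has lift $\gamma+nr$ for some integer $n$, and \eqref{eq:dominate} at $j^*$ gives $n\geqslant0$. Suppose that some word $z$ has lift $\gamma$. By \eqref{eq:dominate} and \eqref{eq:lift} we have $h^0\geqslant0$, and $h^0_l>0$ whenever $h_l(z)>0$. So $\sum h^0_le_{f_l}$ is a word with lift $\gamma$, and it contains $i^*$ and every letter of $E_2$ that occurs in any word with this lift.

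By symmetry we also have $n\leqslant1$. Define $h^1$ by $\sum h^1_l\tilde g_l=\gamma+r$. Then $h^1_{j^*}\gg D$. If any word has lift $\gamma+r$, then $\sum h^1_le_{g_l}$ is such a word, and it contains every letter of $E_2$ that occurs in one.

Thus $\Delta(E_2,\beta')$ is a union of at most two non-empty simplices, with vertex sets $E_2\cap\supp h^0$ and $E_2\cap\supp h^1$. Since it has non-zero reduced homology, both are present and they are disjoint. Then $H_j(E_2,\beta')\neq0$ only for $j=1$, so $\wt(\beta')=N+1$. Finally, $h^0_l=h^1_l=0$ for a wide layer, by Lemma \ref{lem:narrow}.
\end{proof}

What remains is a count.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
If the theorem failed, there would be a sequence satisfying \eqref{eq:sequence} with $N>V-c$ at every index. Rewrite \eqref{eq:extreme} as
\[ h^1-h^0=r-\Sigma,\qquad\Sigma:=\sum_l\big(h^1_l\delta_{g_l}-h^0_l\delta_{f_l}\big). \]
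Each non-zero vector $\delta_{g_l}$ or $-\delta_{f_l}$ is $tr+o(1)$ with $0<t=o(1)$, and is non-zero at $j^*$. So $\Sigma_j=0$ when $r_j$ is bounded, and otherwise
\[ 0\leqslant\frac{\Sigma_j}{r_j}\leqslant(1+o(1))\frac{\Sigma_{j^*}}{r_{j^*}}=(1+o(1))\Big(1-\frac{h^1_{j^*}}{r_{j^*}}\Big)<1. \]
Hence $h^1_l-h^0_l$ has the same sign as $r_l$ for every $l\in B$.

Put $\nu(a)=\sum_{j:\,r_j>0}(\delta_a)_j$. Within a layer this integer is strictly increasing with $t_a$, and it vanishes at $l$. Let $p_l=-\nu(f_l)$ and $q_l=\nu(g_l)$. Summing the entries of $h^1$, we obtain
\[ N+1=\sum_{j:\,r_j>0}(r_j-\Sigma_j)+\sum_l\min(h^0_l,h^1_l)=D-\sum_l\kappa_l, \]
where $\kappa_l:=h^1_lq_l+h^0_lp_l-\min(h^0_l,h^1_l)$. For each $l$, either $p_l+q_l\geqslant1$ or $\min(h_l^0,h_l^1)=0$. In both cases
\[ \kappa_l\geqslant(h^1_l-h^0_l)^+q_l+(h^0_l-h^1_l)^+p_l. \]
So $\kappa_l\geqslant q_l$ if $r_l>0$, $\kappa_l\geqslant p_l$ if $r_l<0$, and $\kappa_l\geqslant0$ if $r_l=0$.

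Suppose that $a\notin B$ lies in $H(B)$ and in the layer of $l$. Then $\tilde a+\theta r\geqslant0$ for some real $\theta$. The $l$-coordinate of this vector is $1+\theta r_l$ and is less than $1$, so $\theta r_l<0$. Also $\tilde a$ is negative at $i^*$ if $t_a>0$, and at $j^*$ if $t_a<0$, so $\theta t_a<0$. Hence $\nu(a)$ is non-zero and has the sign of $r_l$. The layer of $l$ therefore contains at most $\kappa_l$ such letters $a$.

At most $V-D$ letters lie outside $H(B)$. Indeed, we may remove them one at a time, always taking a vertex of the current convex hull, and each removal lowers the normalised volume by at least $1$. Altogether
\[ c-1=|A\setminus B|\leqslant\sum_l\kappa_l+V-D=V-N-1. \]
So $N\leqslant V-c$, which is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sumsets}]
Now let $N$ be any positive integer with $N\geqslant\reg(A)$. By Theorem \ref{thm:reg} it suffices to show that $|NA|=P_A(N)$ and that \eqref{eq:structure} holds. We have $H^0_{\mathfrak m}(R)=0$, as $R$ is a domain, and $H^i_{\mathfrak m}(R)_N=0$ for $i\geqslant1$, as $N>\reg(A)-i$. The Grothendieck--Serre formula \cite[Appendix 1]{E05} gives
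\[ |NA|-P_A(N)=\sum_i(-1)^i\dim_\Bbbk H^i_{\mathfrak m}(R)_N=0. \]
The variables corresponding to the vertices of $H(A)$ generate $\mathfrak m$ up to radical. So the \v Cech complex identifies $H^1_{\mathfrak m}(R)$ with the quotient by $R$ of the intersection of its localisations at these variables. If $x$ lies in the right-hand side of \eqref{eq:structure}, then $(x,N)\in S+\Z(a,1)$ for each vertex $a$, so the corresponding monomial lies in this intersection. As $H^1_{\mathfrak m}(R)_N=0$, we conclude that $x\in NA$. The opposite inclusion in \eqref{eq:structure} always holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CE00} J.~F. Canny and I.~Z. Emiris. A subdivision-based algorithm for the sparse resultant. \emph{J. ACM}, 47:417--451, 2000.

\bibitem{CH26} G.~Caviglia and K.~Hilmer. Bounds for regularity of toric varieties in terms of multiplicity. arXiv:2610.03368.

\bibitem{CG21} M.~J. Curran and L.~Goldmakher. Khovanskii's theorem and effective results on sumset structure. \emph{Discrete Anal.}, Paper No.~27, 2021.

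\bibitem{EW20} F.~Eisenbrand and R.~Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz lemma. \emph{ACM Trans. Algorithms}, 16, Article~5, 2020.

\bibitem{E05} D.~Eisenbud. \emph{The geometry of syzygies}. Graduate Texts in Mathematics 229. Springer, 2005.

\bibitem{EG84} D.~Eisenbud and S.~Goto. Linear free resolutions and minimal multiplicity. \emph{J. Algebra}, 88:89--133, 1984.

\bibitem{GGG26} I.~Garc\'ia-Marco, P.~Gimenez, and M.~Gonz\'alez-S\'anchez. Castelnuovo--Mumford regularity of toric varieties with at most one singular point. arXiv:2603.18162.

\bibitem{GS20} A.~Granville and G.~Shakan. The Frobenius postage stamp problem, and beyond. \emph{Acta Math. Hungar.}, 161:700--718, 2020.

\bibitem{GSW23} A.~Granville, G.~Shakan, and A.~Walker. Effective results on the size and structure of sumsets. \emph{Combinatorica}, 43:1139--1178, 2023.

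\bibitem{GSW25} A.~Granville, J.~Smith, and A.~Walker. Improved stability for the size and structure of sumsets. \emph{Combinatorial Theory}, 5, 2025. arXiv:2406.03275.

\bibitem{GW21} A.~Granville and A.~Walker. A tight structure theorem for sumsets. \emph{Proc. Amer. Math. Soc.}, 149:4073--4082, 2021.

\bibitem{GS80} V.~S. Grinberg and S.~V. Sevast'yanov. Value of the Steinitz constant. \emph{Funct. Anal. Appl.}, 14:125--126, 1980.

\bibitem{GLP83} L.~Gruson, R.~Lazarsfeld, and C.~Peskine. On a theorem of Castelnuovo, and the equations defining space curves. \emph{Invent. Math.}, 72:491--506, 1983.

\bibitem{HH03} J.~Herzog and T.~Hibi. Castelnuovo--Mumford regularity of simplicial semigroup rings with isolated singularity. \emph{Proc. Amer. Math. Soc.}, 131:2641--2647, 2003.

\bibitem{K92} A.~G. Khovanskii. The Newton polytope, the Hilbert polynomial and sums of finite sets. \emph{Funktsional. Anal. i Prilozhen.}, 26(4):57--63, 1992.

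\bibitem{L22} V.~F. Lev. The structure of higher sumsets. \emph{Proc. Amer. Math. Soc.}, 150:5165--5177, 2022.

\bibitem{MP18} J.~McCullough and I.~Peeva. Counterexamples to the Eisenbud--Goto regularity conjecture. \emph{J. Amer. Math. Soc.}, 31:473--496, 2018.

\bibitem{MS05} E.~Miller and B.~Sturmfels. \emph{Combinatorial commutative algebra}. Graduate Texts in Mathematics 227. Springer, 2005.

\bibitem{PS98} I.~Peeva and B.~Sturmfels. Syzygies of codimension 2 lattice ideals. \emph{Math. Z.}, 229:163--194, 1998.

\bibitem{S96} B.~Sturmfels. \emph{Gr\"obner bases and convex polytopes}. University Lecture Series 8. Amer. Math. Soc., 1996.

\bibitem{S97} B.~Sturmfels. Equations defining toric varieties. In \emph{Algebraic geometry---Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, Part~2, pages 437--449. Amer. Math. Soc., 1997.

\end{thebibliography}
\end{document}
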